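\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}

\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cO{{\mathcal O}}
\def\fm{{\mathfrak m}}
\def\Cr{\mathrm{Cr}}
\def\PGL{\mathsf{PGL}}
\def\GL{\mathsf{GL}}
\def\SL{\mathsf{SL}}
\def\Mat{\mathrm{Mat}}
\def\ord{\mathrm{ord}}
\def\id{\mathrm{id}}
\def\Spec{\operatorname{Spec}}

\begin{document}

\title[Generating the space Cremona group]{Pseudo-regularizable maps generate the space Cremona group}
\author{Claude}
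\date{Autonomous unpublished manuscript}

\begin{abstract}
We study generators of the Cremona group of $\bP^3$ over an algebraically closed field of characteristic zero. We prove that every element, after composition with de Jonqui\`eres maps, lifts to a pseudo-automorphism of an iterated blowup of $\bP^3$ in points and smooth curves. It follows that $\Cr_3(\bC)$ is generated by pseudo-regularizable maps. This settles the one dimension left open by Lin and Shinder, with the answer opposite to theirs in dimensions $n\geq4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Cremona group $\Cr_n(\Bbbk)$ consists of the birational self-maps of $\bP^n$ over a field $\Bbbk$. One would like to know whether it is generated by maps that become automorphisms, or nearly so, on a suitable model. An element of $\Cr_n(\Bbbk)$ is \emph{regularizable} if it induces an automorphism of some birational model of $\bP^n$. It is \emph{pseudo-regularizable} if it induces a \emph{pseudo-automorphism} of some model, that is, a birational self-map such that neither it nor its inverse has an exceptional divisor. For the plane there is a classical answer.

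\begin{theo}[Noether, Castelnuovo]\label{theo:NC}
If $\Bbbk$ is algebraically closed, every element of $\Cr_2(\Bbbk)$ is a product of linear maps and copies of the standard quadratic involution.
\end{theo}

All these generators are regularizable. Cheltsov conjectured that regularizable elements generate in every dimension \cite[Conjecture 1.12]{Ch}. Lin and Shinder disproved this, even with pseudo-regularizable elements allowed.

\begin{theo}[{\cite[Theorem 1.2]{LS1}}]\label{theo:LS}
The pseudo-regularizable elements generate a proper subgroup of $\Cr_n(\Bbbk)$ if $n=3$ and $\Bbbk$ is a number field, and if $n\geq4$ and $\Bbbk\subset\bC$.
\end{theo}

Their obstruction is the \emph{motivic invariant} $c$, a homomorphism that counts with signs the birational classes of the exceptional divisors of a map and of its inverse. It was refined by Genevois, Lonjou and Urech \cite{GLU}. The invariant $c$ vanishes on $\Cr_3(\bC)$, and whether this group is generated by pseudo-regularizable elements has remained open, see \cite[Section 1.2]{LS2}. De Jonqui\`eres maps do not suffice: by Blanc, Lamy and Zimmermann \cite[Theorem C]{BLZ}, they lie, together with the linear maps, in the kernel of a surjection $\Cr_3(\bC)\to\bZ/2$.

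We show that the answer is positive. Let $J\subset\Cr_3(\Bbbk)$ be the subgroup generated by the \emph{de Jonqui\`eres maps}, by which we mean the maps that send a general line through some point of $\bP^3$ to itself.

\begin{theo}[Proposition \ref{prop:main}, Corollary \ref{coro:gen}]\label{theo:main}
Let $\Bbbk$ be algebraically closed of characteristic zero. For every $f\in\Cr_3(\Bbbk)$ there exist $\chi_1,\chi_2\in J$ and a sequence of blowups of points and smooth curves $X\to\bP^3$ such that $\chi_1f\chi_2$ lifts to a pseudo-automorphism of $X$.

In particular, $\Cr_3(\Bbbk)$ is generated by pseudo-regularizable elements, and one may require the models to be smooth and projective.
\end{theo}

Together with Theorems \ref{theo:NC} and \ref{theo:LS}, this completes the picture over $\bC$.

\begin{theo}[Corollary \ref{coro:iff}]
The group $\Cr_n(\bC)$ is generated by pseudo-regularizable elements if and only if $n\leq3$.
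\end{theo}

Thus every homomorphism defined on $\Cr_3(\bC)$ that kills the pseudo-regularizable elements, such as the one of \cite{GLU}, is trivial. Moreover, a homomorphism that kills $J$ takes each of its values on a single pseudo-automorphism (Corollary \ref{coro:hom}).

The proof turns the vanishing of $c$ into a construction. The equality $c(f)=0$ gives an abstract matching between the divisors that $f$ contracts and those that it extracts. We realize this matching by a product of shears $x_i\mapsto x_i+b$, where $b$ is a rational function of the other two coordinates. The difficulty is that the shears have exceptional divisors of their own, which have to be matched in turn. However, these all lie over three fixed points at infinity, and the divisors contracted and extracted by one shear differ only by the sign of $x_i$. We arrange beforehand that $f$ is tangent to $-\id$ at these three points. Then $f$ itself matches all the new divisors, however many shears are used.

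Producing pseudo-automorphisms by closing up the orbits of exceptional divisors is a well-known method, see \cite{BK,Mc,BDK}. The closest construction is that of Blanc \cite{Bl}, who composes involutions whose base loci lie in a hypersurface fixed pointwise by all of them. These works treat special families of maps, whereas here $f$ is arbitrary. We use the action on divisorial valuations as in \cite{CC,LU}, and we move curves by a variant of the argument of Mella and Polastri \cite{MP,Me}. Besides the vanishing of $c$, the main external input is Cutkosky's toroidalization theorem \cite{Cu}.

Our construction gives no control over indeterminacy curves, so it does not answer Cheltsov's original question.

\begin{ques}
Is $\Cr_3(\bC)$ generated by regularizable elements?
\end{ques}

The paper is organized as follows. Section \ref{sect:pre} sets up the language of valuations. In Section \ref{sect:approx}, we construct de Jonqui\`eres maps with prescribed behaviour at finitely many valuations. Section \ref{sect:simple} uses them to reduce to maps whose exceptional divisors come from ordinary blowups. Section \ref{sect:shear} constructs the shears and proves Theorem \ref{theo:main}.

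\section{Preliminaries}\label{sect:pre}

From now on, $\Bbbk$ is algebraically closed of characteristic zero, $K=\Bbbk(\bP^3)$ and $G=\Cr_3(\Bbbk)$. Curves are irreducible. The letter $\Omega$ always denotes a dense open subset of $\bP^3$.

\subsection{Valuations and clusters}
A \emph{valuation} of $K$ means the order of vanishing along a prime divisor on a normal model. Its \emph{center} on a model is a scheme-theoretic point. If no model is named, the center is taken on $\bP^3$. So $v$ is \emph{centered in $\Omega$} if the closure of its center meets $\Omega$. The group $G$ acts on valuations by $(fv)(r)=v(r\circ f)$.

Let $\cA$ be the set of prime divisors of $\bP^3$. A \emph{cluster} is a finite set of valuations disjoint from $\cA$. For clusters $V,V'$ we write
\[
f\colon V\to V'\qquad\text{if}\qquad f(\cA\cup V)=\cA\cup V'.
\]
In this case $f(\cA\cup V\cup T)=\cA\cup V'\cup fT$ for any set $T$ of valuations, a fact we use without comment. If $X\to\bP^3$ is a proper birational morphism from a smooth threefold and $V$ is its set of exceptional divisors, then $f$ lifts to a pseudo-automorphism of $X$ if and only if $f\colon V\to V$.

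For a non-generic point $z$ of a smooth variety, let $\ord_z$ be the $\fm_z$-adic order. A cluster is \emph{simple} if each of its elements is $\ord_z$ for some $z\in\bP^3$. Such an element is a \emph{point valuation} or a \emph{curve valuation} according as $z$ is closed or is the generic point of a curve. A map which is a local isomorphism at $z$ sends $\ord_z$ to the order at the image of $z$.

A valuation centered at a closed point is \emph{monomial} in regular parameters $y_1,y_2,y_3$ if its value on a power series in the $y_i$ is the least value of a monomial occurring in it. Its \emph{weights} are the positive integers $v(y_i)$, whose greatest common divisor is $1$.

\subsection{The motivic invariant}
For $f\in G$, the invariant $c(f)$ is the sum of the birational classes of the divisors contracted by $f^{-1}$, minus the same sum for $f$. It lies in the free abelian group on birational classes of surfaces.

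\begin{theo}[{\cite[Proposition 2.6]{LS1}}]\label{theo:c}
We have $c(f)=0$ for all $f\in G$.
\end{theo}

Two simple clusters are \emph{matched} if there is a bijection between their centers under which corresponding centers have $\Bbbk$-isomorphic residue fields.

\begin{lemm}\label{lemm:match}
Let $f\colon V\to V'$, where $V,V'$ are simple and contain the same number of point valuations. Then $V$ and $V'$ are matched.
\end{lemm}

\begin{proof}
The divisors contracted by $f^{-1}$ form the set $fV\cap\cA$, and those contracted by $f$ form $f^{-1}V'\cap\cA$. The remaining elements of $V$ and $V'$ correspond under $f$. Hence, in terms of residue fields,
\[
0=c(f)=\sum_{v\in V}[\Bbbk(v)]-\sum_{v\in V'}[\Bbbk(v)].
\]
The point valuations cancel. A curve $C$ contributes $[C\times\bP^1]$, and this class determines the birational class of $C$.
\end{proof}

\subsection{Closeness and tangency}
Let $v$ be a valuation and $x_1,x_2,x_3$ affine coordinates. We say that $\varphi\in G$ is \emph{$v$-close} to $\psi\in G$ if the numbers $v(x_i\circ\varphi-x_i\circ\psi)$ are large. For each $r\in K$, the number $v(r\circ\varphi-r\circ\psi)$ tends to infinity with them, so the resulting topology does not depend on the coordinates.

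\begin{lemm}\label{lemm:cont}
Suppose that the valuation ring of $\psi v$ is a localization of a $\Bbbk$-algebra $R$, and that $v(r\circ\varphi-r\circ\psi)>0$ for all $r$ in a generating set of $R$. Then $\varphi v=\psi v$. In particular, $\varphi v=\psi v$ whenever $\varphi$ is sufficiently $v$-close to $\psi$.
\end{lemm}

\begin{proof}
The valuation $\varphi v$ is nonnegative on $R$ and has the same center in $\Spec R$ as $\psi v$. So its valuation ring dominates that of $\psi v$, and the two coincide. For the last claim, take $R$ finitely generated.
\end{proof}

An \emph{\'etale germ} $\psi\colon p\to p'$ is a rational self-map of $\bP^3$ which is defined and \'etale at the closed point $p$, with $\psi(p)=p'$.

\begin{defi}
Let $\psi\colon p\to p'$ be an \'etale germ, $v$ a valuation centered at $p$, and $N\geq2$. A map $\varphi\in G$ is \emph{$N$-tangent to $\psi$ at $v$} if
\[
v(r\circ\varphi-r\circ\psi)\geq N\,v(\fm_p)\qquad\text{for all }r\in\cO_{\bP^3,p'}.
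\]
\end{defi}

It is enough to test this on affine coordinates around $p'$, and the condition depends only on $\psi$ modulo $\fm_p^N$. The map $\varphi$ need not be defined at $p$.

\begin{lemm}\label{lemm:tan}
Let $\varphi$ be $N$-tangent to $\psi\colon p\to p'$ at $v$.
\begin{enumerate}
\item The valuation $\varphi v$ is centered at $p'$. If $\varphi'$ is $N$-tangent to $\psi'$ at $\varphi v$, then $\varphi'\varphi$ is $N$-tangent to $\psi'\psi$ at $v$.
\item Let $x_1,x_2,x_3$ be affine coordinates with origin $p'$. If $v$ is monomial in the $x_i\circ\psi$ with weights less than $N$, then $\varphi v$ is monomial in the $x_i$ with the same weights.
\end{enumerate}
\end{lemm}

\begin{proof}
As $\psi$ is \'etale and $N\geq2$, we have $(\varphi v)(\fm_{p'})=v(\fm_p)$. Now (1) follows by writing
\[
r\circ\varphi'\varphi-r\circ\psi'\psi=(r\circ\varphi'-r\circ\psi')\circ\varphi+\bigl((r\circ\psi')\circ\varphi-(r\circ\psi')\circ\psi\bigr).
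\]
In (2), we have $x_i\circ\varphi=(x_i\circ\psi)(1+\varepsilon_i)$ with $v(\varepsilon_i)>0$. So $v(P\circ\varphi)=v(P\circ\psi)$ for every polynomial $P$ in the $x_i$.
\end{proof}

\subsection{De Jonqui\`eres maps}\label{sect:jonq}
Let $o\in\bP^3$ be a closed point. Projection from $o$ makes the blowup of $o$ a $\bP^1$-bundle $\pi\colon P\to B=\bP^2$, and the exceptional divisor $E$ is a section. Put $F=\Bbbk(B)$. The de Jonqui\`eres maps with \emph{vertex} $o$ form the group $J_o\simeq\PGL_2(F)$ of birational self-maps of $P$ over $B$. The groups $J_o$ generate $J$. They contain all transvections, so $\PGL_4(\Bbbk)\subset J$.

The prime divisors of $P$ form the set $\cA\cup\{\ord_o\}$. It consists of the divisors dominating $B$, which are permuted by $J_o$, and the divisors $\gamma_D=\pi^{-1}(D)$ for curves $D\subset B$. Write $\cO_D$ for the local ring of $B$ along $D$, and trivialize $P$ over it. If $\varphi\in J_o$ is given by a matrix in $\GL_2(\cO_D)$, then $\varphi\gamma_D=\gamma_D$. If it is given by a matrix $M$ over $\cO_D$ whose determinant is a uniformizer, then it is an elementary transformation over $\cO_D$, by the Smith normal form. In that case $\varphi^{-1}\gamma_D$ and $\varphi\gamma_D$ are the orders along the sections over $D$ defined by the kernel and the image of $M|_D$.

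If $v\notin\cA$ has center $z\neq o$, then $v|_F$ is a nontrivial discrete valuation with center $\pi(z)$. Restrictions with different centers are inequivalent.

\section{Approximation by de Jonqui\`eres maps}\label{sect:approx}

We show that one can prescribe a de Jonqui\`eres map independently at finitely many valuations, at the cost of simple clusters in general position.

\begin{lemm}\label{lemm:approx}
Let $T$ be a cluster with no element centered at $o$. For $v\in T$, let $\psi_v\in J_o$ depend only on the equivalence class of $v|_F$. Let $\cD$ be the set of curves $D\subset B$ such that $\ord_D$ is equivalent to $v|_F$ for some $v\in T$, and put $\psi_D=\psi_v$ for such $v$. Then for any $\Omega$ there exist $\varphi\in J_o$, as $v$-close to $\psi_v$ as we wish for all $v\in T$, and finite sets $Z,Z'$ of curve valuations centered in $\Omega$, such that
\begin{multline*}
\varphi\bigl(\cA\cup\{\ord_o\}\cup Z\cup\{\psi_D^{-1}\gamma_D:D\in\cD\}\bigr)\\
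=\cA\cup\{\ord_o\}\cup Z'\cup\{\psi_D\gamma_D:D\in\cD\}.
\end{multline*}
\end{lemm}

\begin{proof}
We may assume $o\notin\Omega$. Trivialize $P$ outside a general line $L_\infty\subset B$, and represent elements of $J_o$ by matrices. Let $w_1,\dots,w_r$ represent the classes of $\ord_{L_\infty}$ and of the $v|_F$. Besides the required closeness, we impose
\[
\varphi\gamma_{L_\infty}=\gamma_{L_\infty},\qquad \varphi^{\pm1}\gamma_D=\psi_D^{\pm1}\gamma_D\quad(D\in\cD).
\]
By Lemma \ref{lemm:cont}, all these conditions hold if, for each $i$, the matrix of $\varphi$ lies in a certain nonempty $w_i$-adically open subset of $\GL_2(F)$. By weak approximation, these subsets have a common element $M_0/q$, where $q$ and the entries of $M_0$ are forms of the same degree $d$.

Choose a linear form $\ell$ vanishing at none of the centers of the $w_i$. Let $Q$ be the product of the equations of the one-dimensional centers and of one general \emph{auxiliary} line through each zero-dimensional center. Put
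\[
M=\ell^{\,m\deg Q-d}M_0+Q^mM_1,\qquad M_1\in\Mat_2(\Bbbk).
\]
For $m$ large, $M/(\ell^{\,m\deg Q-d}q)$ is $w_i$-adically close to $M_0/q$ for all $i$ and all $M_1$. So the map $\varphi$ defined by $M$ satisfies our conditions. The auxiliary lines are not components of $\{\ell\det M_0=0\}$, so $\varphi$ fixes $\gamma_D$ for each auxiliary line $D$.

It remains to consider curves meeting $B^\circ=\{Q\neq0\}$. On $B^\circ$ we have $M/Q^m=\mu+M_1$ for a fixed morphism $\mu\colon B^\circ\to\Mat_2$. Take $M_1$ general. By Kleiman's transversality theorem, $\mu+M_1$ misses the zero matrix and is transversal to the locus of matrices of rank one. So $\det M$ is reduced on $B^\circ$.

The pairs $(x,M')\in B^\circ\times\Mat_2$ with $M'$ of rank one form an irreducible variety of dimension $5$. Those for which the kernel or the image of $M'$, viewed as a point of $\pi^{-1}(x)$, lies outside $\Omega$ form a subset of dimension at most $4$. On this subset, the map $(x,M')\mapsto M'-\mu(x)$ has a finite fiber over the general matrix $M_1$. Hence, for each component $D$ of $\{\det M=0\}$ meeting $B^\circ$, both $\varphi^{-1}\gamma_D$ and $\varphi\gamma_D$ are curve valuations centered in $\Omega$. Let $Z$ consist of the former and $Z'$ of the latter. The formula follows from Section \ref{sect:jonq}.
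\end{proof}

The next lemma is a version of the generation of jets by shears and overshears, familiar from Anders\'en--Lempert theory \cite{AL}.

\begin{lemm}\label{lemm:jet}
Let $\psi\colon p\to p$ be an \'etale germ. For any $N$ and $\Omega$, the germ $\psi$ agrees modulo $\fm_p^N$ with a product of maps $\psi_l\in J_{o_l}$ which fix $p$ and are local isomorphisms there, where $o_l\in\Omega\setminus\{p\}$ and the lines $\overline{po_l}$ are pairwise distinct.
\end{lemm}

\begin{proof}
Take affine coordinates with origin $p$ whose plane at infinity meets $\Omega$. We use maps $x\mapsto x+h(x)e$, where $e$ is a vector and $h$ is a form with $\partial_e^2h=0$. If such a map is dominant, it is a de Jonqui\`eres map whose vertex is the point $[e]$ at infinity.

In a general basis, the leading principal minors of the linear part of $\psi$ are nonzero. The linear part is then a product of three invertible maps, each changing one coordinate.

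Suppose now that $\psi$ is the identity in degrees less than $d$, where $d\geq2$. It suffices to write its term of degree $d$ as a sum of vector fields $h\,e$ as above, with $[e]$ in a given dense open set. Indeed, we can exclude the directions used earlier, and combine summands with the same direction. By density, the span of these fields is also the span over all $e$, so it is a $\GL_3$-submodule. The module of homogeneous vector fields of degree $d$ is a sum of two nonisomorphic irreducible modules, one of which is the kernel of the divergence. The span contains $x_1^d\partial_3$ and $x_1^{d-1}x_3\partial_3$, so it is the whole module.
\end{proof}

\begin{lemm}\label{lemm:germ}
Let $\psi\colon p\to p'$ be an \'etale germ, $U$ a cluster centered at $p$, and $S$ a cluster with no element centered at $p$ or $p'$. For any $N\geq2$ and $\Omega$, there exists $\varphi\in J$ such that
\begin{itemize}
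\item $\varphi$ is $N$-tangent to $\psi$ at every element of $U$;
\item $\varphi$ fixes every element of $S$, and is $N$-tangent to the identity at those centered at closed points;
\item $\varphi\colon Z\to Z'$ for simple clusters $Z,Z'$ which are centered in $\Omega$ and contain the same number of point valuations.
\end{itemize}
\end{lemm}

\begin{proof}
We first write $\psi$, modulo $\fm_p^N$, as $\psi_m\cdots\psi_1$, with the following properties. The map $\psi_l\in J_{o_l}$ is a local isomorphism from $p_{l-1}$ to $p_l$, where $p_0=p$ and $p_m=p'$. The vertices $o_l\in\Omega\setminus\{p_{l-1},p_l\}$ are distinct. The line $L_l=\overline{o_lp_{l-1}}$ contains no center of $S$ and no other vertex.

To do so when $p\neq p'$, choose a general point $p_1$ and general points $o_1\in\overline{pp_1}$ and $o_2\in\overline{p_1p'}$, and move $p$ to $p_1$ and then to $p'$ by linear maps in $J_{o_1}$ and $J_{o_2}$. The remaining factors, or all factors when $p=p'$, come from Lemma \ref{lemm:jet}, applied after removing finitely many lines from $\Omega$.

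Put $O=\{\ord_{o_1},\dots,\ord_{o_m}\}$. We construct $\varphi_l\in J_{o_l}$ and sets $Z_l,Z_l'$ successively, and write $\Phi_l=\varphi_l\cdots\varphi_1$. Choose $\Omega_l\subset\Omega$ disjoint from $L_1,\dots,L_m$ on which $\Phi_{l-1}^{-1}$ is an open immersion into $\Omega$. Apply Lemma \ref{lemm:approx} with vertex $o_l$ and open set $\Omega_l$. Prescribe $\psi_l$ on $\Phi_{l-1}U$, which is centered at $p_{l-1}$, and the identity on
\[
S\cup(O\setminus\{\ord_{o_l}\})\cup Z_1'\cup\dots\cup Z_{l-1}'.
\]
This is allowed, since no center of the latter cluster lies on $L_l$. All the maps $\psi_D$ are the identity. By induction,
\[
\Phi_m\colon\ O\cup\bigcup_l\Phi_{l-1}^{-1}Z_l\ \to\ O\cup\bigcup_lZ_l'.
\]
By Lemmas \ref{lemm:cont} and \ref{lemm:tan}(1), the map $\varphi=\Phi_m$ has the required properties.
\end{proof}

\section{Cremona maps with simple clusters}\label{sect:simple}

In this section we simplify the exceptional divisors of a map and of its inverse at the same time.

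\begin{prop}\label{prop:simple}
For every $f\in G$, the double coset $JfJ$ contains a map $f'\colon V\to V'$ with $V$ and $V'$ simple.
\end{prop}

We first isolate a class of clusters that can be simplified, and show that every map admits such clusters on both sides. We then simplify one side at a time, in such a way that the other side acquires only simple clusters.

\subsection{Admissible clusters}

\begin{defi}\label{defi:adm}
Let $z$ be a point of codimension $2$ or $3$ on a smooth model $Y$ of $K$, and $U$ a nonempty finite set of valuations with center $z$ on $Y$. We define inductively when $U$ is \emph{admissible}, and assign a \emph{length} to each such description.
\begin{enumerate}
\item[(a)] The point $z$ has codimension $2$, and $U$ is the set of exceptional divisors of a sequence of blowups of closed points over $\Spec\cO_{Y,z}$. The length is $|U|-1$.
\item[(b)] The point $z$ is closed, and all elements of $U$ are monomial in the same regular parameters $y_1,y_2,y_3$. The length is $\sum_{v\in U}\bigl(v(y_1y_2y_3)-2\bigr)-1$.
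\item[(c)] The point $z$ is closed, and there is a curve $C\ni z$, smooth at $z$, such that on the blowup of $C$ near $z$, the subsets of $U$ with a given center are admissible or empty. The length is $1$ plus the sum of the lengths of the nonempty subsets.
\end{enumerate}
The length of $U$ is the least length of a description. A cluster $V$ is \emph{admissible} if its \emph{pieces}, that is, the nonempty subsets with a given center on $\bP^3$, are admissible. Its length is the sum of their lengths.
\end{defi}

These notions are preserved by local isomorphisms. An admissible cluster has length $0$ if and only if it is simple.

\begin{theo}[Cutkosky {\cite[Theorem 0.1]{Cu}}]\label{theo:cut}
Let $W_0\to Y_0$ be a birational morphism of smooth projective threefolds over $\Bbbk$. There exist sequences of blowups of points and smooth curves $W\to W_0$ and $Y\to Y_0$ such that the induced map $W\to Y$ is a morphism, and is toroidal with respect to a simple normal crossing divisor $\Delta\subset Y$ and its preimage, which also has simple normal crossings.
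\end{theo}

A birational toroidal morphism is crepant for the two boundaries and is an isomorphism outside them. So its exceptional divisors have log discrepancy $0$ with respect to $(Y,\Delta)$. Those centered at a closed point are therefore monomial in the equations of three components of $\Delta$ through that point.

\begin{lemm}\label{lemm:adm}
For every $f\in G$ there are admissible clusters $V,V'$ with $f\colon V\to V'$.
\end{lemm}

\begin{proof}
Resolve $f$ by smooth blowups $W_0\to\bP^3$, and apply Theorem \ref{theo:cut} to the resulting morphism from $W_0$ to the target. Let $V,V'$ be the sets of exceptional divisors of the two morphisms $W\to\bP^3$. Each of these morphisms has the form
\[
W\to Y_m\to\dots\to Y_0=\bP^3,
\]
where the first arrow is toroidal or the identity, and the others are smooth blowups. For $z\in Y_i$ of codimension at least $2$, let $U(i,z)$ be the set of divisors of $W$ with center $z$. We show by descending induction on $i$ that $U=U(i,z)$ is admissible if it is nonempty.

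If $z$ has codimension $2$, then $U$ is of type (a), by the factorization of proper birational morphisms of regular two-dimensional schemes. So let $z$ be closed. For $i=m$, the set $U$ is of type (b). Let $i<m$. If $Y_{i+1}\to Y_i$ is an isomorphism over $z$, there is nothing to prove. If it blows up a curve through $z$, then $U$ is of type (c).

Suppose that it blows up $z$. Choose regular parameters of $\cO=\cO_{Y_i,z}$ with $v(y_1)=v(\fm_z)$ for all $v\in U$. All elements of $U$ are nonnegative on the rings
\[
\cO\subset\cO[y_2/y_1]\subset\cO[y_2/y_1,y_3/y_1].
\]
The middle ring defines a chart of the blowup of $C=\{y_1=y_2=0\}$. The centers of $U$ in this chart lie on the fiber $\Lambda=\{y_1=y_3=0\}$. The last ring defines a chart both of the blowup of $\Lambda$ and of $Y_{i+1}$. By induction, the elements of $U$ centered at a given closed point of $\Lambda$ form a set of type (c). Those centered at the generic point of $\Lambda$ are $\ord_\Lambda=\ord_z$ together with some sets $U(i+1,z')$ with $z'$ of codimension $2$. They form a set of type (a). Thus $U$ is of type (c) with respect to $C$.
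\end{proof}

\subsection{Constructing the simplifying maps}

\begin{lemm}\label{lemm:resolve}
Let $V$ be an admissible cluster. For any $\Omega$ there exist $\varphi\in J$ and simple clusters $Z,V'$, with $Z$ centered in $\Omega$, such that $\varphi\colon V\cup Z\to V'$.
\end{lemm}

\begin{proof}
Suppose that $V$ has positive length. It suffices to find $\varphi\colon V\cup Z\to V_1$ with $Z$ simple and centered in $\Omega$, and $V_1$ admissible of smaller length. We can then apply induction to $V_1$ and an open set on which $\varphi^{-1}$ is an open immersion into $\Omega$.

Let $U$ be a piece of positive length, with center $z$, and fix a shortest description of it. Put $S=V\setminus U$. Shrink $\Omega$ so that it contains no center of $V$. In each application of Lemma \ref{lemm:approx}, we shrink the open set further, so that the new curve valuations have centers different from all other centers involved. They then form pieces of length $0$.

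\smallskip
\emph{Case 1: $U$ is of type (a).} Let $C$ be the closure of $z$, and choose a general vertex $o\in\Omega$. Then $\pi$ maps $C$ birationally onto a curve $D$, and no center of $S$ maps to the generic point of $D$. So $z$ is a rational point of the closed fiber of $P_{\cO_D}\simeq\bP^1_{\cO_D}$. Blow up $z$ and contract the strict transform of this fiber. The result is again isomorphic to $\bP^1_{\cO_D}$, which defines $\psi\in J_o$ with $\psi^{-1}\gamma_D=\ord_z$.

The contracted fiber meets the exceptional divisor over $C$ in the section which assigns to $x\in C$ the plane spanned by $o$ and the tangent line at $x$. As $o$ is general, this section is not the center of an element of $U\setminus\{\ord_z\}$. So the contraction is a local isomorphism at these centers. After composing $\psi$ with a general constant matrix, their images and the center of $\psi\gamma_D$ lie outside $E$. Thus $\psi(U\setminus\{\ord_z\})$ is a union of pieces of type (a), of total length at most $|U|-2$, and $\psi\gamma_D$ is a curve valuation with a different center. All these centers dominate $D$.

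Apply Lemma \ref{lemm:approx} with $\psi$ on $U$ and the identity on $S$. Since $\ord_z\in U$, we obtain
\[
\varphi\colon\ V\cup\{\ord_o\}\cup Z\ \to\ S\cup\psi(U\setminus\{\ord_z\})\cup\{\psi\gamma_D,\ord_o\}\cup Z'.
\]

\smallskip
\emph{Case 2: $U$ is of type (c), or is a single valuation of type (b).} There is a curve $C$, smooth at $z$, whose blowup splits $U$ into admissible sets of smaller total length. For a single monomial valuation, we may assume that its weights satisfy $a_1<a_2$, and we take $C=\{y_1=y_2=0\}$. The new weights are $(a_1,a_2-a_1,a_3)$.

Choose a general vertex $o\in\Omega$. The line $L=\overline{oz}$ meets $C$ only at $z$, is not tangent to $C$, and contains no center of $S$. Put $\cO=\cO_{B,\pi(z)}$ and write $P\setminus E$ over $\cO$ as $\Spec\cO[\eta]$. The ideal of $C$ there is $(s,\eta-\beta)$, with $s,\beta\in\cO$. The map
\[
\psi\colon\eta\mapsto(\eta-\beta)/s
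\]
identifies a chart of the blowup of $C$ with $\Spec\cO[\eta]$. This chart misses one point over $z$, which corresponds to the plane spanned by $o$ and the tangent line to $C$. As $o$ is general, this point is not a center of $U$. So $\psi U$ is a union of admissible pieces, centered on $L\setminus\{o\}$, of smaller total length than $U$. Lemma \ref{lemm:approx}, with $\psi$ on $U$ and the identity on $S$, gives
\begin{equation}\label{eqn:case2}
\varphi\colon\ V\cup\{\ord_o\}\cup Z\ \to\ S\cup\psi U\cup\{\ord_o\}\cup Z'.
\end{equation}

\smallskip
\emph{Case 3: $U$ is of type (b) and $|U|\geq2$.} After renumbering the parameters, the ratio $v(y_1)/v(y_2)$ is not constant on $U$. Write $U=U_0\sqcup U_1$, where $U_0$ is the set on which it takes one of its values. Choose affine coordinates $x_1,x_2,x_3$ with origin $z$ such that the $x_3$-axis $L$ contains no center of $S$ and its point at infinity $o$ lies in $\Omega$.

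Apply Lemma \ref{lemm:germ} to the germ $(y_1,y_2,y_3)\colon z\to z$, the clusters $U$ and $S\cup\{\ord_o\}$, the open set $\Omega\setminus L$, and a large $N$. We get $\varphi_1\colon Z_1\to Z_1'$. By Lemma \ref{lemm:tan}(2), the elements of $\varphi_1U$ are monomial in the $x_i$, with unchanged weights. Hence the restrictions to $F=\Bbbk(x_1,x_2)$ of elements of $\varphi_1U_0$ are inequivalent to those of elements of $\varphi_1U_1$.

Now apply Lemma \ref{lemm:approx} with vertex $o$ and an open set on which $\varphi_1^{-1}$ is an open immersion into $\Omega$. Prescribe $x_3\mapsto x_3+1$ on $\varphi_1U_1$, and the identity on $\varphi_1U_0\cup S\cup Z_1'$. We get $\varphi_2$ and sets $Z_2,Z_2'$ such that $\varphi=\varphi_2\varphi_1$ satisfies
\[
\varphi\colon\ V\cup\{\ord_o\}\cup Z_1\cup\varphi_1^{-1}Z_2\ \to\ S\cup\varphi U_0\cup\varphi U_1\cup\{\ord_o\}\cup Z_1'\cup Z_2'.
\]
Here $\varphi U_0$ and $\varphi U_1$ are pieces of type (b) at two different points of $L$. The sum of their lengths is less than the length of $U$.
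\end{proof}

\subsection{Proof of Proposition \ref{prop:simple}}
Take $f\colon V\to V'$ as in Lemma \ref{lemm:adm}. Apply Lemma \ref{lemm:resolve} to $V'$ and an open set on which $f^{-1}$ is an open immersion whose image contains no center of $V$. We get $\varphi\colon V'\cup Z\to V_1'$ with $V_1'$ simple. Then
\[
\varphi f\colon V\cup f^{-1}Z\to V_1',
\]
and $V\cup f^{-1}Z$ is admissible. Apply Lemma \ref{lemm:resolve} to this cluster and an open set on which $\varphi f$ is an open immersion. We get $\chi\colon V\cup f^{-1}Z\cup Z_1\to V_1$ with $V_1$ simple. Finally,
\[
\varphi f\chi^{-1}\colon V_1\to V_1'\cup\varphi fZ_1,
\]
and both clusters are simple. \qed

\section{Pseudo-automorphisms from shears}\label{sect:shear}

We now prove the first assertion of Theorem \ref{theo:main}.

\begin{prop}\label{prop:main}
For every $f\in G$ there exist $g\in JfJ$ and a sequence of blowups of points and smooth curves $X\to\bP^3$ such that $g$ lifts to a pseudo-automorphism of $X$.
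\end{prop}

Fix an affine chart $\bA^3\subset\bP^3$ with coordinates $x_1,x_2,x_3$. For $\{i,j,k\}=\{1,2,3\}$ we use the following notation:
\begin{itemize}
\item $e_i$ is the point at infinity of the $x_i$-axis;
\item $\pi_i$, $B_i$, $E_i$ and $F_i=\Bbbk(x_j,x_k)$ are the objects of Section \ref{sect:jonq} for the vertex $e_i$, and we identify $E_i$ with $B_i$;
\item $\iota_i$ is the linear involution $x_i\mapsto-x_i$.
\end{itemize}
The functions $1/x_i$, $x_j/x_i$, $x_k/x_i$ are affine coordinates with origin $e_i$. In these coordinates $\iota_i=-\id$.

\subsection{Normalizing the map $f$}

\begin{lemm}\label{lemm:norm}
Every double coset in $J\backslash G/J$ contains a map $f\colon V\to V'$ such that $V,V'$ are matched simple clusters centered in $\bA^3$, and $f$ is $4$-tangent to $\iota_i$ at $\ord_{e_i}$ for $i=1,2,3$.
\end{lemm}

\begin{proof}
Start with $f\colon V\to V'$ as in Proposition \ref{prop:simple}. Suppose that $V'$ has more point valuations than $V$, and let $\ord_z$ be one of them. Carry out the construction \eqref{eqn:case2} for the cluster $V'$, with $U=\{\ord_z\}$, with $C$ a line through $z$, and with an open set on which $f^{-1}$ is an open immersion. On the blowup of $C$, the valuation $\ord_z$ is the order along the fiber over $z$. So $\psi(\ord_z)$ is a curve valuation. Replacing $f$ by $\varphi f$ keeps both clusters simple. It adds one point valuation on the source, and does not change their number on the target. Repeating this, or doing the same for $f^{-1}$, we make the two numbers equal.

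Next, compose $f$ with general linear maps on both sides. Then all centers lie in $\bA^3$, the map $f$ is a local isomorphism at each $e_i$, and the points $p_i=f(e_i)$ are distinct points of $\bA^3$ which are not centers of $V'$. Consider the germs $\psi_i=\iota_if^{-1}\colon p_i\to e_i$.

For $i=1,2,3$ in turn, apply Lemma \ref{lemm:germ} to $\psi_i$, with $N=4$,
\[
U=\{\ord_{p_i}\},\qquad S=V'\cup\{\ord_{e_j}:j<i\}\cup\{\ord_{p_j}:j>i\},
\]
and replace $f\colon V\to V'$ by $\varphi f\colon V\cup f^{-1}Z\to V'\cup Z'$. Here we take $\Omega\subset\bA^3$ containing no center of $U\cup S$, such that the current $f^{-1}$ is an open immersion of $\Omega$ into $\bA^3$. The clusters remain simple and centered in $\bA^3$, with equal numbers of point valuations. By Lemma \ref{lemm:tan}, the $i$-th step sends $\ord_{p_i}$ to $\ord_{e_i}$, and the final map has the required tangencies. Its clusters are matched by Lemma \ref{lemm:match}.
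\end{proof}

\subsection{Geometry of shears}
A \emph{shear in direction $i$} is a map $\tau\colon x_i\mapsto x_i+b$ with $b\in F_i$. It lies in $J_{e_i}$ and fixes $\ord_{e_i}$. We call it \emph{good} if
\begin{itemize}
\item the polar divisor of $b$ on $B_i=\bP^2$ is a sum of distinct smooth conics, and
\item $\ord_a(b)\geq3$ at the two points $a=\pi_i(e_j)$, $j\neq i$.
\end{itemize}

Let $\Gamma\subset B_i$ be a smooth conic, $s$ a uniformizer of $\cO_\Gamma$, and $\beta\in F_i$ a function with a simple pole along $\Gamma$. We define two valuations by their rings:
\begin{equation}\label{eqn:rings}
u_\Gamma:\quad\cO_\Gamma[sx_i]_{(s)},\qquad\qquad v_{\Gamma,\beta}:\quad\cO_\Gamma[x_i-\beta]_{(s)}.
\end{equation}
The second depends only on $\beta$ modulo $\cO_\Gamma$. Both take the value $1$ on $s$ and on $1/x_i$, and the value $0$ on $x_j$ and $x_k$. So both are centered at $e_i$.

The valuation $u_\Gamma$ is the exceptional divisor of the blowup of $\Gamma\subset E_i$, whose ideal is $(s,1/x_i)$. On this divisor, the ideal $(s,sx_i-s\beta)$ defines a curve which maps birationally onto $\Gamma$. The blowup of that curve has exceptional divisor $v_{\Gamma,\beta}$.

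For a good shear $\tau\colon x_i\mapsto x_i+b$, put
\[
O^\pm(\tau)=\{v_{\Gamma,\pm b}:\ \Gamma\text{ is a polar conic of }b\}.
\]
The shear fixes $\gamma_D$ whenever $b$ is regular along $D$, which includes the line at infinity. For a polar conic $\Gamma$ it sends $v_{\Gamma,-b}$ to $\gamma_\Gamma$, and $\gamma_\Gamma$ to $v_{\Gamma,b}$. Therefore
\begin{equation}\label{eqn:shear}
\tau\colon O^-(\tau)\to O^+(\tau).
\end{equation}

\begin{lemm}\label{lemm:fix}
Let $v$ be one of $\ord_{e_i}$, $u_\Gamma$, $v_{\Gamma,\beta}$. If $\theta\in G$ is $4$-tangent to the identity at $v$, then $\theta v=v$.
\end{lemm}

\begin{proof}
Write $\delta(r)=v(r\circ\theta-r)$. We have $\delta\geq4$ on $1/x_i$, $x_j/x_i$ and $x_k/x_i$, and $v(x_i)=-1$. Hence
\[
\delta(x_i)\geq2,\qquad\delta(x_j)\geq3,\qquad\delta(x_k)\geq3.
\]
For $v=\ord_{e_i}$, apply Lemma \ref{lemm:cont} to $\Bbbk[1/x_i,x_j,x_k]$. In the other two cases we get $\delta\geq3$ on $\cO_\Gamma$. As $s$ and $1/\beta$ are uniformizers of $\cO_\Gamma$, it follows that $\delta(sx_i)\geq2$ and $\delta(\beta)\geq1$. Now apply Lemma \ref{lemm:cont} to the polynomial rings in \eqref{eqn:rings}.
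\end{proof}

The next lemma says that the valuations created by one shear are not disturbed by the others, and that $f$ reverses their sign.

\begin{lemm}\label{lemm:action}
Let $\Gamma\subset B_i$ and $\beta$ be as above.
\begin{enumerate}
\item Every good shear fixes $\ord_{e_i}$ and $u_\Gamma$. It also fixes $v_{\Gamma,\beta}$, unless it has direction $i$ and $\Gamma$ is one of its polar conics.
\item Let $f$ be as in Lemma \ref{lemm:norm}. Then $f$ fixes $\ord_{e_i}$. There is a finite set of conics in $B_i$, depending only on $f$, such that for $\Gamma$ outside this set and for all $\beta$,
\[
fu_\Gamma=u_\Gamma,\qquad fv_{\Gamma,\beta}=v_{\Gamma,-\beta}.
\]
\end{enumerate}
\end{lemm}

\begin{proof}
(1) For a shear in direction $i$, this is clear from \eqref{eqn:rings}. Indeed, $sb\in\cO_\Gamma$ always, and $b\in\cO_\Gamma$ if $\Gamma$ is not polar.

Consider a good shear $x_j\mapsto x_j+b$ with $j\neq i$, and let $v$ be one of the three valuations. The point $a=\pi_j(e_i)\in B_j$ has coordinates $1/x_i$ and $x_k/x_i$. Both have value $1$. Their ratio $x_k$ has transcendental residue, because $x_k$ is nonconstant on $E_i$ and on any smooth conic. Hence $v|_{F_j}=\ord_a$ and $v(b)\geq3$. The shear adds $b/x_i$ to one of the coordinates at $e_i$ and fixes the other two. So it is $4$-tangent to the identity at $v$, and Lemma \ref{lemm:fix} applies.

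(2) The map $\theta=\iota_if$ is $4$-tangent to the identity at $\ord_{e_i}$. So for each of the three coordinates $r$ at $e_i$, the function $x_i^4(r\circ\theta-r)$ on the blowup of $e_i$ is regular at the generic point of $E_i$. It is then regular at the generic point of all but finitely many curves $\Gamma\subset E_i$. For such $\Gamma$, the map $\theta$ is $4$-tangent to the identity at $u_\Gamma$ and at every $v_{\Gamma,\beta}$. By Lemma \ref{lemm:fix}, $f$ acts on all these valuations as $\iota_i$ does. The formulas follow from \eqref{eqn:rings}.
\end{proof}

\subsection{Constructing the shears}
We first show that good shears are plentiful.

\begin{lemm}\label{lemm:conics}
Let $a_1,\dots,a_r$ be distinct non-generic points of the scheme $\bP^2$, let $b_t\in\cO_{\bP^2,a_t}$, and let $N\geq1$. There is $b\in\Bbbk(\bP^2)$ with $\ord_{a_t}(b-b_t)\geq N$ for all $t$, whose polar divisor is a sum of distinct smooth conics. These conics can be taken outside any given finite set.
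\end{lemm}

\begin{proof}
Let $\widetilde B$ be the blowup of $\bP^2$ at those $a_t$ which are closed. Each $\ord_{a_t}$ is a prime divisor on $\widetilde B$. Let $\Sigma$ be $N$ times the sum of these divisors. The $b_t$ define a section $\sigma$ of $\cO_\Sigma$ outside finitely many closed points.

Below, a \emph{conic} on $\widetilde B$ is the strict transform of a smooth conic, which is neither in the given finite set nor a component of $\Sigma$. Infinitely many conics pass through each point of $\widetilde B$. Let $Q_0$ be a sum of distinct conics, with many of them through each point where $\sigma$ is undefined. At such a point, the equation of $Q_0$ lies in a high power of the maximal ideal. So $\sigma$ extends to a section of $\cO(Q_0)|_\Sigma$.

Let $H$ be the class of the sum of one general conic and, for each closed $a_t$, one general conic through $a_t$. It is base point free and positive on all curves, hence ample. For $m$ large we have
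\[
\mathrm H^1\bigl(\widetilde B,\cO(Q_0+mH-\Sigma)\bigr)=0.
\]
Choose $Q_1\sim mH$ such that $Q=Q_0+Q_1$ is a sum of distinct conics. Then $\sigma$, viewed as a section of $\cO(Q)|_\Sigma$, lifts to a section of $\cO(Q)$. This section is the required rational function.
\end{proof}

The chain of coordinate changes in the following proof is in the spirit of \cite{MP,Me}.

\begin{lemm}\label{lemm:trans}
Let $V,V'$ be matched simple clusters centered in $\bA^3$. There is a product $h$ of good shears with $hV'=V$. The polar conics of its factors can be taken pairwise distinct and outside any given finite sets of conics in $B_1,B_2,B_3$.
\end{lemm}

\begin{proof}
Let $T$ be a simple cluster centered in $\bA^3$. A \emph{step} from $T$ consists of a direction $i$ and a function $b_a\in\cO_{B_i,a}$ for each point $a$ which is the image under $\pi_i$ of a center of $T$. Its result is obtained by applying the shear $x_i\mapsto x_i+b_{\pi_i(z)}$ to each $\ord_z\in T$. That shear is a local isomorphism at $z$.

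Every step is realized by one good shear. Indeed, the restriction of $\ord_z$ to $F_i$ is equivalent to $\ord_{\pi_i(z)}$. The points $\pi_i(z)$ lie in the affine plane, while the points $\pi_i(e_j)$ lie at infinity. By Lemma \ref{lemm:conics}, we can choose $b$ close to $b_a$ at the former and close to $0$ at the latter, avoiding the given conics and those used earlier. Then Lemma \ref{lemm:cont} applies.

It remains to join $V'$ to $V$ by steps. Let $R$ be the product of the residue fields of the centers of $V'$. Call a tuple in $R^n$ \emph{generating} if the map $\Spec R\to\bA^n$ that it defines is injective and induces isomorphisms on residue fields. A generating triple determines a simple cluster. As the clusters are matched, $V'$ and $V$ are given by generating triples $\xi$ and $\eta$. The following operations on a generating triple are steps:
\begin{itemize}
\item adding a constant multiple of one entry to another;
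\item replacing one entry by any element of $R$, if the other two form a generating pair.
\end{itemize}

Call $\alpha\in R$ \emph{nonconstant} if it is transcendental over $\Bbbk$ in each factor different from $\Bbbk$. Let $\Lambda\subset R$ be a finite-dimensional subspace containing the entries of a generating triple. A general element of $\Lambda$ is nonconstant. We claim that if $\alpha$ is nonconstant, then $(\alpha,\theta)$ is generating for general $\theta\in\Lambda$.

To see this, consider the embeddings of the factors different from $\Bbbk$ into $\overline{\Bbbk(t)}$ which send $\alpha$ to $t$. There are finitely many, and they induce pairwise distinct linear maps on $\Lambda$. So they take distinct values on a general $\theta$. The same holds for the projections to the factors equal to $\Bbbk$. This proves the claim.

Steps of the first kind generate $\SL_3(\Bbbk)$. So we may assume that $\xi_1,\eta_1$ are nonconstant and that $(\xi_1,\xi_2)$ and $(\eta_1,\eta_2)$ are generating. Take a general $\theta$ in the span of the entries of $\xi$. Then $(\xi_1,\theta)$ and $(\eta_1,\theta)$ are generating, and
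\begin{multline*}
(\xi_1,\xi_2,\xi_3)\mapsto(\xi_1,\xi_2,\theta)\mapsto(\xi_1,\eta_1,\theta)\\
\mapsto(\eta_1,\eta_1,\theta)\mapsto(\eta_1,\eta_2,\theta)\mapsto(\eta_1,\eta_2,\eta_3)
\end{multline*}
is a sequence of steps of the second kind.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
We may assume that $f\colon V\to V'$ is as in Lemma \ref{lemm:norm}. Every smooth projective curve embeds into $\bP^3$. Taking general translates, we find a simple cluster $V_0$ which is matched with $V$ and centered in $\bA^3$, such that the closures of its centers are smooth, pairwise disjoint, and miss $e_1,e_2,e_3$.

By Lemma \ref{lemm:trans}, there are good shears $\tau_1,\dots,\tau_m$ and an index $n\leq m$ such that
\[
\tau_n\cdots\tau_1V_0=V,\qquad\tau_m\cdots\tau_{n+1}V'=V_0.
\]
We choose their polar conics pairwise distinct and outside the finite sets of Lemma \ref{lemm:action}(2). Put
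\[
g=\tau_m\cdots\tau_{n+1}\,f\,\tau_n\cdots\tau_1\in JfJ.
\]
Let $S$ consist of the three valuations $\ord_{e_i}$ and of the $u_\Gamma$ for all polar conics $\Gamma$. Write $O_l^\pm=O^\pm(\tau_l)$, and put
\[
T=V_0\cup S\cup\bigcup_{l\leq n}O_l^-\cup\bigcup_{l>n}O_l^+.
\]
By Lemma \ref{lemm:action}, all factors of $g$ fix $S$ pointwise, the shear $\tau_l$ fixes $O_{l'}^\pm$ pointwise for $l'\neq l$, and $fO_l^+=O_l^-$ for all $l$. Together with \eqref{eqn:shear}, this gives
\begin{align*}
\tau_n\cdots\tau_1&\colon\ T\ \to\ V\cup S\cup\bigcup_lO_l^+,\\
f&\colon\ V\cup S\cup\bigcup_lO_l^+\ \to\ V'\cup S\cup\bigcup_lO_l^-,\\
\tau_m\cdots\tau_{n+1}&\colon\ V'\cup S\cup\bigcup_lO_l^-\ \to\ T.
\end{align*}
Hence $g\colon T\to T$.

We now construct $X$. Blow up the closures of the centers of $V_0$ and the points $e_1,e_2,e_3$. For each polar conic $\Gamma$, the cluster $T$ contains $u_\Gamma$ and exactly one valuation $v_{\Gamma,\beta}$. Taking the conics one at a time, blow up the closure of the center of $u_\Gamma$, and then that of $v_{\Gamma,\beta}$.

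The blowups made for the other conics are isomorphisms over the generic point of $\Gamma\subset E_i$. So, by the description after \eqref{eqn:rings}, each of the two centers is a projective curve mapping birationally onto the smooth conic $\Gamma$. It is therefore smooth. The two exceptional divisors are $u_\Gamma$ and $v_{\Gamma,\beta}$.

The result is a sequence of blowups of points and smooth curves $X\to\bP^3$ whose set of exceptional divisors is exactly $T$. Since $g\colon T\to T$, the map $g$ lifts to a pseudo-automorphism of $X$. \qed

\begin{coro}\label{coro:gen}
Every $f\in\Cr_3(\Bbbk)$ is a product of de Jonqui\`eres involutions and one element conjugate to a pseudo-automorphism of a smooth projective threefold. In particular, $\Cr_3(\Bbbk)$ is generated by elements which are pseudo-regularizable on smooth projective models.
\end{coro}

\begin{proof}
Write $g=\chi_1f\chi_2$ as in Proposition \ref{prop:main}. Then
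\[
f=(\chi_2\chi_1)^{-1}\cdot\chi_2g\chi_2^{-1}.
\]
The group $\PGL_2(F)$ is generated by involutions, so $J$ is generated by de Jonqui\`eres involutions. An involution is regularizable on a smooth projective model, by equivariant resolution of singularities.
\end{proof}

\begin{coro}\label{coro:iff}
The group $\Cr_n(\bC)$ is generated by pseudo-regularizable elements if and only if $n\leq3$.
\end{coro}

\begin{proof}
The case $n=1$ is trivial. For $n=2$, $n=3$ and $n\geq4$, use Theorem \ref{theo:NC}, Corollary \ref{coro:gen} and Theorem \ref{theo:LS}, respectively.
\end{proof}

\begin{coro}\label{coro:hom}
Let $\rho$ be a homomorphism from $\Cr_3(\Bbbk)$ to a group, trivial on $J$. Then every element of its image is $\rho(g)$ for a map $g$ that lifts to a pseudo-automorphism of an iterated smooth blowup of $\bP^3$. In particular, over $\bC$ there is such a pseudo-automorphism outside the normal subgroup generated by the linear and de Jonqui\`eres maps.
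\end{coro}

\begin{proof}
The homomorphism $\rho$ is constant on each double coset $JfJ$, so Proposition \ref{prop:main} applies. For the last claim, take the surjection $\Cr_3(\bC)\to\bZ/2$ of \cite[Theorem C]{BLZ}.
\end{proof}

\begin{thebibliography}{BDK14}

\bibitem[AL92]{AL}
E.~Anders\'en and L.~Lempert, \emph{On the group of holomorphic automorphisms of $\bC^n$}, Invent. Math. \textbf{110} (1992).

\bibitem[BDK14]{BDK}
E.~Bedford, J.~Diller, and K.~Kim, \emph{Pseudoautomorphisms with invariant elliptic curves}, arXiv:1401.2386.

\bibitem[BK06]{BK}
E.~Bedford and K.~Kim, \emph{Periodicities in linear fractional recurrences: degree growth of birational surface maps}, Michigan Math. J. \textbf{54} (2006).

\bibitem[Bla13]{Bl}
J.~Blanc, \emph{Dynamical degrees of (pseudo)-automorphisms fixing cubic hypersurfaces}, Indiana Univ. Math. J. \textbf{62} (2013), arXiv:1204.4256.

\bibitem[BLZ21]{BLZ}
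J.~Blanc, S.~Lamy, and S.~Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. \textbf{226} (2021), arXiv:1901.04145.

\bibitem[CC19]{CC}
S.~Cantat and Y.~Cornulier, \emph{Commensurating actions of birational groups and groups of pseudo-automorphisms}, J. \'Ec. polytech. Math. \textbf{6} (2019).

\bibitem[Che04]{Ch}
I.~Cheltsov, \emph{Regularization of birational automorphisms}, Math. Notes \textbf{76} (2004).

\bibitem[Cut04]{Cu}
S.~D.~Cutkosky, \emph{Toroidalization of birational morphisms of 3-folds}, arXiv:math/0407258. Published in greater generality as \emph{Toroidalization of dominant morphisms of 3-folds}, Mem. Amer. Math. Soc. \textbf{190} (2007).

\bibitem[GLU23]{GLU}
A.~Genevois, A.~Lonjou, and C.~Urech, \emph{On a theorem by Lin and Shinder through the lens of median geometry}, arXiv:2312.05197.

\bibitem[LS24]{LS1}
H.-Y.~Lin and E.~Shinder, \emph{Motivic invariants of birational maps}, Ann. of Math. \textbf{199} (2024), arXiv:2207.07389.

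\bibitem[LS25]{LS2}
H.-Y.~Lin and E.~Shinder, \emph{Unboundedness for motivic invariants of birational automorphisms}, arXiv:2510.00290.

\bibitem[LU21]{LU}
A.~Lonjou and C.~Urech, \emph{Actions of Cremona groups on CAT(0) cube complexes}, Duke Math. J. \textbf{170} (2021), arXiv:2001.00783.

\bibitem[McM07]{Mc}
C.~T.~McMullen, \emph{Dynamics on blowups of the projective plane}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{105} (2007).

\bibitem[Mel22]{Me}
M.~Mella, \emph{Equivalent birational embedding IV: reduced varieties}, arXiv:2203.15645.

\bibitem[MP09]{MP}
M.~Mella and E.~Polastri, \emph{Equivalent birational embeddings}, Bull. Lond. Math. Soc. \textbf{41} (2009), arXiv:0906.4858.

\end{thebibliography}

\end{document}
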